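\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\hgt}{ht}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fr{\mathfrak{r}}
\newcommand\cF{\mathcal{F}}
\newcommand\ps[1]{[\![#1]\!]}
\newcommand\ls[1]{(\!(#1)\!)}

\begin{document}

\title[Systems of quadratic forms over Laurent series fields]
{Zeros of systems of quadratic forms over Laurent series fields in several
variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
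Let $k$ be an algebraically closed field of characteristic not~$2$. We prove
that any $r$ quadratic forms in more than $2^nr$ variables over
$k\ls{t_1,\dots,t_n}$ have a non-trivial common zero in that field. This is the
$C_n$ property for systems of degree two, and the bound is optimal for all $n$
and $r$. The system may be arbitrarily singular. The result extends to function
fields over equicharacteristic excellent henselian local domains.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic not $2$, let
$R=k\ps{t_1,\dots,t_n}$ and let $K$ be the fraction field of $R$. Our aim is to
prove that \emph{every system of $r$ quadratic forms over $K$ in more than
$2^nr$ variables has a non-trivial zero over $K$}, cf.\
Theorem~\eqref{T:main}. The main point is that a suitable part of the system has
a model over $R$ which is \emph{stable} at every non-maximal prime. For such a
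model the linear combinations of the equations modulo $\fm^M$ which have a given
rank form a small variety, uniformly in $M$. A dimension count then produces
approximate zeros of bounded order.

By the theorems of Tsen, Lang and Nagata~\cite{Lang,Nagata} and of
Greenberg~\cite{Greenberg}, the rational function field $k(t_1,\dots,t_n)$ and
the iterated Laurent series field $k\ls{t_1}\cdots\ls{t_n}$ are $C_n$ fields:
any $r$ forms of degree $d$ in more than $d^nr$ variables have a non-trivial
zero. It is an old question whether $K$ has the same property, and our theorem
answers it for $d=2$. We do not treat forms of higher degree or fields of
characteristic~$2$.

The earlier published work on this question is mostly about a single form and
$n=2$. Choi, Dai, Lam and Reznick proved that $\mathbb{C}\ls{t_1,t_2}$ has
$u$-invariant $4$~\cite[Thm.~5.16]{CDLR}. Other two-dimensional fields were
treated by Colliot-Th\'el\`ene, Ojanguren and Parimala~\cite{CTOP}, by
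Leep~\cite{Leep} and by Hu~\cite{Hu}. In any number of variables, Benoist
bounded the Pythagoras number of $\mathbb{R}\ls{t_1,\dots,t_n}$ by
cohomological methods~\cite{Benoist}. In Corollary~\eqref{C:henselian} we obtain
the optimal bound for systems over every finitely generated extension of $K$.
For $r=1$ this is the value predicted by~\cite[Conj.~5.5]{Hu}. Note that our
zeros are rational over the field itself, whereas Leep's property
$\mathcal{A}_n(2)$ in~\cite{Leep} allows an extension of odd degree.

Let us compare our method with the classical ones. Counting coefficients always
gives many zeros modulo $\fm^M$. In one variable such a zero can be divided by a
power of $t$ until it is primitive. In several variables it cannot, and there is
no linear bound in the strong approximation theorem to make up for
this~\cite{Rond}. We therefore follow the $p$-adic approach of Birch and
Lewis~\cite{BL} and Heath-Brown~\cite{HB}, who first minimize the system over a
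discrete valuation ring and then study its reduction; see also~\cite{Kollar}.
In particular, the use of Gauss sums together with a bound for the number of
linear combinations of each rank is taken from~\cite{HB}.

Over $R$ the minimization has to be carried out at primes of all heights, where
there is no discriminant to ensure that it terminates. Termination is proved in
Section~\ref{S:large} by slicing with generic hyperplanes. The slicing enlarges
the residue fields, and we control this in Section~\ref{S:systems} with Kempf's
convexity argument~\cite{Kempf}. Uniform bounds are obtained from ultraproducts
in the manner of~\cite{DS,Schoutens}. The facts that we need about these are
collected in Appendix~\ref{A:limits}.

\section{Stability of systems and base change}\label{S:systems}

All rings are noetherian and contain a field of characteristic not $2$. The
length of a module is denoted $\len$.

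\begin{definition}
A \emph{system} over a ring $A$ is a symmetric bilinear map
$b\colon P\times P\to Q$ of finitely generated $A$-modules. Its base change to an
$A$-algebra $B$ is denoted $b_B\colon P_B\times P_B\to Q_B$. A \emph{subsystem}
is a pair of submodules $(P',Q')$ with $b(P',P')\subseteq Q'$. It is
\emph{cofinite} if the \emph{colengths} $p=\len(P/P')$ and $q=\len(Q/Q')$ are
finite.

A \emph{filtration} of $b$ consists of two increasing families of submodules of
finite colength $P_a\subseteq P$ and $Q_a\subseteq Q$, indexed by the real
numbers $a\geq0$ and equal to $P$ and $Q$ for large $a$, such that
$b(P_a,P_{a'})\subseteq Q_{a+a'}$. Its \emph{weights} are
$$p=\int_0^\infty\len(P/P_a)\,da,\qquad q=\int_0^\infty\len(Q/Q_a)\,da.$$
\end{definition}

\begin{definition}
Let $c>0$. A system is \emph{$c$-stable} if $p\geq cq$ for every cofinite
subsystem. It is \emph{weakly $c$-stable} if $2p\geq cq$ for every filtration.
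\end{definition}

\begin{remark}
A $c$-stable system is weakly $c$-stable, as one sees by integrating the
inequalities for the subsystems $(P_a,Q_{2a})$. Both properties pass from $A$ to
its quotients, by taking inverse images. If $A$ is local, they hold over $A$ as
soon as they hold over $A/\fm^j$ for all large $j$. A flat local homomorphism
$A\to B$ with $\fm_AB=\fm_B$ preserves colengths.
\end{remark}

Stability can be lost under a separable extension of the residue field. This is
the reason for introducing the weak notion.

\begin{lemma}\label{L:separable}
Let $A$ be a finite local algebra over a field $E$, with residue field $E$, and
let $L/E$ be a separable field extension. If $b$ is weakly $c$-stable over $A$,
then it is weakly $c$-stable over $A\otimes_EL$.
\end{lemma}
\begin{proof}
Suppose that some filtration over $A\otimes_EL$ has $2p<cq$. A filtration has
finitely many jumps, and we may restrict to right continuous ones. Those with
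given jumps and dimensions are the points of a closed subscheme of a product of
flag varieties over $E$. This scheme has a point over a separable extension,
hence over a finite Galois extension. So we may assume that $L/E$ is finite
Galois.

A filtration $\cF$ over $A\otimes_EL$ is given by composition series $(P^i)$ and
$(Q^l)$ of the two modules, together with numbers $0\leq v_1\leq v_2\leq\cdots$
and $0\leq w_1\leq w_2\leq\cdots$ such that $w_l\leq v_i+v_j$ whenever
$b(P^i,P^j)\not\subseteq Q^{l-1}$. Its weights are $p=\sum v_i$ and
$q=\sum w_l$. Put
$$\Phi(\cF)=2p-cq+\sum v_i^2+\sum w_l^2 .$$
The possible vectors $(v,w)$ form a finite union of closed polyhedral cones, so
$\Phi$ attains its minimum. The minimum is negative, since we can rescale the
given filtration.

Let $\cF$ and $\cF'$ be two filtrations. The formula
$\cF''_a=\sum_{i+j=2a}\cF_i\cap\cF'_j$, applied to both modules, defines a third
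one. Choose $L$-bases adapted to both $\cF$ and $\cF'$. They are adapted to
$\cF''$, and the number attached to a basis vector by $\cF''$ is the mean of the
numbers attached to it by $\cF$ and $\cF'$. Hence
$2\Phi(\cF'')<\Phi(\cF)+\Phi(\cF')$ unless $\cF=\cF'$. The minimizer is therefore
unique, so it is Galois invariant and descends to $A$. It has $2p<cq$, which is
a contradiction.
\end{proof}

\begin{lemma}\label{L:polynomial}
Let $A$ be of finite type over a field and let $e\geq1$. If $b$ is weakly
$c$-stable over $A$, then it is $2^{-e}c$-stable over $A[z_1,\dots,z_e]$.
\end{lemma}
\begin{proof}
By induction we may take $e=1$. It suffices to consider a cofinite subsystem
$(P',Q')$ over $A[z]$ whose two quotients are supported at one maximal ideal.
Their lengths over $A$ are then $(mp,mq)$, where $m$ is the degree of the residue
field extension. Let $P_j\subseteq P$ consist of the coefficients of $z^j$ in the
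elements of $P'$ of degree at most $j$, and define $Q_j$ likewise. Then
$\sum_j\len(P/P_j)=mp$, $\sum_j\len(Q/Q_j)=mq$ and
$b(P_i,P_j)\subseteq Q_{i+j}$. Thus $(P_{\lfloor a\rfloor},Q_{\lfloor a\rfloor})$
is a filtration with weights $(mp,mq)$, and $2p\geq cq$.
\end{proof}

\begin{theorem}\label{T:basechange}
Let $A\to B$ be a local homomorphism and let $E$ be the residue field of $A$.
Assume that the closed fiber is geometrically regular over $E$ of dimension $e$.
In characteristic $\ell>0$ assume also that $[E:E^\ell]$ is finite. Let $b$ be a
$c$-stable system over $A$.
\begin{enumerate}
\item The system $b_B$ is weakly $2^{-e}c$-stable.
\item If $e\geq1$, then $b_B$ is $2^{-e}c$-stable.
\item Suppose that $e=0$, and that every projective $E$-scheme with a point over
the residue field of $B$ has an $E$-point. Then $b_B$ is $c$-stable.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $j\geq2$. We prove the assertions for $B/\fm_B^j$, so we may replace $A$ by
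$A/\fm_A^j$ and choose a coefficient field $E\subseteq A$. Put
$T=B/(\fm_AB+\fm_B^j)$. The closed fiber is formally smooth over
$E$~\cite[$0_{\mathrm{IV}}$, 22.5.8]{EGA}, so the map of $E$-algebras
$B/\fm_B^j\to T$ has a section. This gives a surjection
$A\otimes_ET\to B/\fm_B^j$, and it is enough to treat $A\otimes_ET$.

If $e=0$, then $T$ is a separable field extension of $E$. In this case (i) is
Lemma~\eqref{L:separable}, and (iii) holds because the subsystems with given
colengths are the points of a projective $E$-scheme. It remains to prove (ii).
Write $T=F[y_1,\dots,y_e]/(y)^j$ with $F$ a coefficient field. In characteristic
zero we can choose $F\supseteq E$, and the two lemmas apply.

In characteristic $\ell$ the field $F$ contains $E^{\ell^i}$ as soon as
$\ell^i\geq j$. Let a cofinite subsystem over $A\otimes_ET$ be given. There is a
subfield $F_0\subseteq F$, finitely generated over $E^{\ell^i}$, such that
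$T_0=F_0[y]/(y)^j$ contains $E$ and the subsystem is defined over
$A\otimes_ET_0$. The residue field $F_0$ of $T_0$ is finitely generated over
$E$, say of transcendence degree $\tau$. By geometric regularity the map of
absolute differentials $\Omega_E\otimes_EF\to\Omega_T\otimes_TF$ is
injective~\cite[Tag~07E5]{Stacks}. Hence so is
$\Omega_E\otimes_EF_0\to\Omega_{T_0}\otimes_{T_0}F_0$, and
$$\dim(\Omega_{T_0/E}\otimes_{T_0}F_0)
=e+\dim\Omega_{F_0}-\dim\Omega_E=e+\tau.$$
Choose $e+\tau$ elements of $T_0$ whose differentials form a basis of this space.
The field $F_0$ is finite over the field generated by $E$ and their residues. We
can therefore name them $w_1,\dots,w_\tau,z_1,\dots,z_e$ in such a way that the
residues of the $w_i$ form a transcendence basis. Then $T_0$ is finite over its
subfield $E_1=E(w_1,\dots,w_\tau)$ and unramified over $E_1[z_1,\dots,z_e]$.

Let $L$ be a separable closure of $E_1$ and let $T_1$ be a local factor of
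$T_0\otimes_{E_1}L$. Base change along $T_0\to T_1$ preserves colengths. The ring
$T_1$ is finite and unramified over $L[z]$, whose closed points have separably
closed residue fields, so it is a quotient of $L[z]$. Thus $A\otimes_ET_1$ is a
quotient of $(A\otimes_EL)[z_1,\dots,z_e]$. As $L/E$ is separable, we conclude by
Lemmas~\eqref{L:separable} and~\eqref{L:polynomial}.
\end{proof}

\section{Subsystems of large colength}\label{S:large}

From now on $R=k\ps{t_1,\dots,t_n}$ with $n\geq1$ and $k$ algebraically closed.
We write $\fm$ for its maximal ideal and $\delta(\fp)=\dim R/\fp$. All residue
fields of $R$ satisfy the finiteness assumption of
Theorem~\eqref{T:basechange}. Let $b$ be a system over $R$. We will see that
stability on the punctured spectrum of a local $R$-algebra controls its
subsystems of large colength.

\begin{definition}
The system $b$ is \emph{$\kappa$-good at $\fp$} if it is
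$2^{\delta(\fp)}\kappa$-stable over $R_\fp$.

A local $R$-algebra $A$ has property $W(c)$ if the following holds for every
non-maximal prime $\fq$ of $A$. Whenever $A_\fq\to B$ is a regular local
homomorphism with closed fiber of dimension $e$, the system $b_B$ is weakly
$2^{\dim(A/\fq)-e}c$-stable.
\end{definition}

For a local ring $A$ and variables $u=(u_1,\dots,u_D)$ we let $A(u)$ be the
localization of $A[u]$ at $\fm_AA[u]$.

\begin{lemma}\label{L:W}
Let $A$ be a local $R$-algebra.
\begin{enumerate}
\item If $A$ has $W(c)$ and $A\to A'$ is a regular local homomorphism with
$\fm_AA'=\fm_{A'}$, then $A'$ has $W(c)$.
\item Suppose that $A$ has $W(c)$ and $\dim A\geq1$. Let $x_1,\dots,x_D$ generate
$\fm_A$ and put $s=\sum u_ix_i$. Then $A'=A(u)/(s)$ has $W(2c)$, and
$\dim A'=\dim A-1$.
\item Let $A=R_\fp\to A'$ be a regular local homomorphism with closed fiber of
dimension $e$. Suppose that $b$ is $\kappa$-good at every prime strictly
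contained in $\fp$, and also at $\fp$ if $e\geq1$. Then $A'$ has
$W(2^{\delta(\fp)-e}\kappa)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fr$ be a non-maximal prime of $A'$ and let $\fq$ be the prime of $A$ below
it. Then $\fq$ is non-maximal, except possibly in (iii) when $e\geq1$. The map
$A_\fq\to A'_\fr$ is regular. In (ii) this holds because $A[u]/(s)$ is a
polynomial ring over the locus where some $x_i$ is invertible. If $e'$ is the
dimension of the closed fiber of $A_\fq\to A'_\fr$, then
$$e'+\dim A'/\fr\leq\dim A'/\fq A'.$$
In the three cases the right hand side equals $\dim A/\fq$, $\dim A/\fq-1$ and
$\delta(\fq)-\delta(\fp)+e$. For (ii), note that $s$ is non-zero in the domain
$(A/\fq)(u)$ for every non-maximal $\fq$, which also gives the value of
$\dim A'$. Dimensions of closed fibers add under composition of flat local
homomorphisms. Hence (i) and (ii) follow from the definition, and (iii) follows
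from Theorem~\eqref{T:basechange}~(i).
\end{proof}

Let $s$ lie in the maximal ideal of a local ring, and let $P'\subseteq P$ be a
submodule of finite colength $p$. For an integer $a\geq0$ put
$(P':s^a)=\{x\in P:s^ax\in P'\}$ and
$$p_a=\len\bigl(P/((P':s^a)+sP)\bigr)
=\len\bigl(s^a(P/P')/s^{a+1}(P/P')\bigr).$$
The sequence $p_a$ is non-increasing. The colength of $(P':s^a)$ is
$\sum_{i\geq a}p_i$, and that of $(P':s^a)+s^jP$ is $p_a+\dots+p_{a+j-1}$. We
define $q_a$ in the same way for $Q'\subseteq Q$. If $(P',Q')$ is a subsystem,
then
\begin{equation}\label{E:colon}
b\bigl((P':s^a),(P':s^{a'})\bigr)\subseteq(Q':s^{a+a'}).
\end{equation}
We call the subsystem \emph{$s$-strong} if $\bigl((P':s^a),(Q':s^a)\bigr)$ is a
subsystem for every $a$.

In the next two statements $(A_\nu)$ is a family of local $R$-algebras of
bounded embedding dimension, with limit $A_\infty$ as in
Appendix~\ref{A:limits}. We begin with subsystems that are concentrated along
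curves.

\begin{lemma}\label{L:thin}
Let $s_\nu\in\fm_{A_\nu}$ and let $(P'_\nu,Q'_\nu)$ be cofinite subsystems of
$b_{A_\nu}$ with colengths $(p_\nu,q_\nu)$. Assume that $q_\nu\to\infty$, and
that $p_\nu\leq\gamma q_\nu$ and $q_{\nu,0}\leq C$ for some constants $\gamma$
and $C$. Let $\fr$ range over the primes of $A_\infty$ with
$\dim A_\infty/\fr=1$.
\begin{enumerate}
\item If $b$ is weakly $2c$-stable over every $(A_\infty)_\fr$, then
$\gamma\geq c$.
\item If $b$ is $2c$-stable over every $(A_\infty)_\fr$ and the subsystems are
$s_\nu$-strong, then $\gamma\geq2c$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $P$ and $Q$ denote the modules over $A_\infty$, and $s$ is the
limit of the $s_\nu$. For real $\theta>0$ put
$$\bar p(\theta)=\lim_\nu p_{\nu,\lfloor\theta q_\nu\rfloor},\qquad
P_\theta=\lim_\nu\,(P'_\nu:s_\nu^{\lfloor\theta q_\nu\rfloor}),$$
and define $\bar q(\theta)$ and $Q_\theta$ likewise. The functions
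$\theta\mapsto p_{\nu,\lfloor\theta q_\nu\rfloor}$ are non-increasing and integer
valued, with integral at most $\gamma$. They are thus bounded by $\gamma/\theta$
and vanish for $\theta>\gamma$. The corresponding functions for $q$ have
integral $1$, are bounded by $C$ and vanish for $\theta>1$. Comparison with
Riemann sums gives, for every $\varepsilon>0$,
\begin{equation}\label{E:integrals}
\int_\varepsilon^\infty\bar p\leq\gamma,\qquad
\int_\varepsilon^\infty\bar q\geq1-\varepsilon C.
\end{equation}

The module $P/(P_\theta+sP)$ has length $\bar p(\theta)$, so $P/P_\theta$ has
dimension at most one. If $\bar p$ is constant near $\theta$, then
$P/(P_\theta+s^jP)$ has length $j\bar p(\theta)$ for every $j$, because
$q_\nu\to\infty$. The associativity formula for
multiplicities~\cite[Thm.~14.7]{Matsumura} then gives
$$\bar p(\theta)=\sum_\fr m_\fr\len(P/P_\theta)_\fr,\qquad
m_\fr=\len A_\infty/(\fr,s),$$
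where the sum is over those $\fr$ that do not contain $s$. This formula and its
analogue for $\bar q$ hold for all but countably many $\theta$. Only finitely
many $\fr$ contribute for $\theta\geq\varepsilon$.

(i) By~\eqref{E:colon}, the family
$(P_{\varepsilon+a},Q_{2\varepsilon+a})_{a\geq0}$ localizes to a filtration at
each $\fr$. We add the resulting inequalities with the coefficients $m_\fr$ and
get $\int_\varepsilon^\infty\bar p\geq c\int_{2\varepsilon}^\infty\bar q$.

(ii) Each $(P_\theta,Q_\theta)$ is a subsystem, so
$\bar p(\theta)\geq2c\bar q(\theta)$ for all but countably many $\theta$.

In both cases we conclude by letting $\varepsilon\to0$ in~\eqref{E:integrals}.
\end{proof}

\begin{theorem}\label{T:large}
Assume that $A_\infty$ has $W(c)$ and let $0<c'<c$. There is a constant $C$ such
that, for almost all $\nu$, every cofinite subsystem of $b_{A_\nu}$ with $q>C$
satisfies $p\geq c'q$.
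\end{theorem}
\begin{proof}
We use induction on $\dim A_\infty$. If it is zero, then almost all $A_\nu$ have
the same finite length, and $q$ is bounded.

Suppose that $\dim A_\infty\geq1$ and that the statement fails. Then there are
subsystems $(P'_\nu,Q'_\nu)$ with $p_\nu<c'q_\nu$ and $q_\nu\to\infty$. Choose
generators $x_{\nu,1},\dots,x_{\nu,D}$ of the maximal ideal of $A_\nu$, put
$s_\nu=\sum u_ix_{\nu,i}$, and extend the subsystems to $A_\nu(u)$. Let $A'$ be
the limit of the rings $A_\nu(u)$. By Lemmas~\eqref{L:regular}~(ii)
and~\eqref{L:W}, the ring $A'$ has $W(c)$, while $A'/(s)$ has $W(2c)$ and smaller
dimension. The latter ring is the limit of the rings $A_\nu(u)/(s_\nu)$.

Fix $c''$ with $c'<c''<c$ and drop the index $\nu$. The images of $(P':s^a)$ and
$(Q':s^{2a})$ modulo $s$ form a subsystem with colengths $(p_a,q_{2a})$. By
induction there is a constant $C_1$ such that, for almost all $\nu$ and all $a$,
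$$q_{2a}>C_1\quad\Longrightarrow\quad
p_a\geq2c''q_{2a}\geq c''(q_{2a}+q_{2a+1}).$$
Let $a_0$ be the least integer with $q_{2a_0}\leq C_1$. The colengths
$(\tilde p,\tilde q)$ of the subsystem
$\bigl((P':s^{a_0}),(Q':s^{2a_0})\bigr)$ satisfy
$$c''\tilde q-\tilde p\geq c''q-p\geq(c''-c')q\to\infty.$$
Lemma~\eqref{L:thin}~(i) applies to these subsystems with $\gamma=c''$ and gives
$c''\geq c$, a contradiction.
\end{proof}

\section{Existence of good models}

We now construct a model which is good on the punctured spectrum of $R$, one
height at a time. The first result ensures that only finitely many primes of
each height need attention.

\begin{proposition}\label{P:open}
Let $b$ be a system over $R$ which is $\kappa$-good at $\fp$ and at all primes
contained in $\fp$, and let $0<\kappa'<\kappa$. Then the primes of $V(\fp)$ at
which $b$ is not $\kappa'$-good are not dense in $V(\fp)$.
\end{proposition}
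\begin{proof}
Suppose that they are dense. Then we can choose a family $(\fp_\nu)$ of such
primes, and an ultrafilter, so that each element of $R\setminus\fp$ lies outside
almost all $\fp_\nu$. We may assume that $e=\delta(\fp)-\delta(\fp_\nu)$ is
constant, and $e\geq1$ because $\fp_\nu\neq\fp$. Let $A_\infty$ be the limit of
the rings $R_{\fp_\nu}$ and put $c=2^{\delta(\fp)-e}\kappa$ and
$c'=2^{\delta(\fp)-e}\kappa'$.

By Lemma~\eqref{L:regular}~(i), the map $R_\fp\to A_\infty$ is regular with
closed fiber of dimension $e$. So $A_\infty$ has $W(c)$ by
Lemma~\eqref{L:W}~(iii), and $b$ is $c$-stable over $A_\infty$ by
Theorem~\eqref{T:basechange}~(ii). For each $\nu$ choose a subsystem over
$R_{\fp_\nu}$ with $p_\nu<c'q_\nu$. By Theorem~\eqref{T:large} the colengths are
bounded, hence constant, for almost all $\nu$. The limit is then a cofinite
subsystem over $A_\infty$ with $p<c'q$, which is impossible.
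\end{proof}

\begin{theorem}\label{T:model}
Let $b\colon K^N\times K^N\to K^r$ be a system with $N>2^nr$. There exist a
number $\kappa>1$ and finitely generated $R$-modules $0\neq P\subseteq K^N$ and
$Q\subseteq K^r$ with $b(P,P)\subseteq Q$, such that $b\colon P\times P\to Q$ is
$\kappa$-good at every non-maximal prime of $R$.
\end{theorem}
\begin{proof}
Choose $\kappa_0>\kappa_1>\dots>\kappa_{n-1}>1$ with $N>2^n\kappa_0r$. For
$h=0,\dots,n-1$ we construct a pair $(P,Q)$ which is $\kappa_h$-good at all
primes of height at most $h$.

Let $(U,U')$ be a subsystem over $K$ for which $\dim U-2^n\kappa_0\dim U'$ is
maximal. The maximum is positive, so $U\neq0$, and by maximality $(U,U')$ is
$2^n\kappa_0$-stable. For $h=0$ take any finitely generated $P$ and $Q$ which
span $U$ and $U'$ and satisfy $b(P,P)\subseteq Q$.

Let $h\geq1$ and let $(P,Q)$ be the pair constructed for $h-1$. Consider the
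closure of the set of primes at which it is not $\kappa_h$-good. By
Proposition~\eqref{P:open}, every irreducible component of this closure has
codimension at least $h$. Hence the set contains only finitely many primes of
height $h$.

Let $\fp$ be one of them and put $c'=2^{\delta(\fp)}\kappa_h$. By
Lemmas~\eqref{L:regular}~(i) and~\eqref{L:W}~(iii), the limit of the constant
family $R_\fp$ has $W(2^{\delta(\fp)}\kappa_{h-1})$. Theorem~\eqref{T:large}
shows that $p-c'q$ takes only finitely many negative values on the cofinite
subsystems of $(P_\fp,Q_\fp)$. Choose one for which it is minimal. Since
colengths are additive, this subsystem is $c'$-stable. Replace $(P,Q)$ by its
inverse image. This changes nothing outside $V(\fp)$, so we can treat the
finitely many primes one after another.
\end{proof}

\section{Linear combinations of given rank}

In this section $b\colon P\times P\to Q$ is a system over $R$ which is
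$\kappa$-good at every non-maximal prime. It induces a bilinear map of the
finite-dimensional $k$-vector spaces $X_M=P/\fm^MP$ and $Y_M=Q/\fm^MQ$. Let
$\Lambda_{M,\rho}\subseteq Y_M^\vee$ be the locally closed subvariety of linear
forms $\lambda$ such that $\lambda\circ b$ has rank $\rho$ on $X_M$. We will
bound its dimension. To get the optimal constant we need stability along curves,
and not merely weak stability.

\begin{lemma}\label{L:curves}
Let $F$ be an extension field of $k$, let $A=F\ps{t_1,\dots,t_n}$ and let $\fr$
be a prime with $\dim A/\fr=1$. Then $b$ is $2\kappa$-stable over $A_\fr$.
\end{lemma}
\begin{proof}
The map $R\to A$ is regular because $k$ is perfect. The prime $\fq=\fr\cap R$ is
not maximal, and the closed fiber of $R_\fq\to A_\fr$ has dimension
$e=\hgt\fr-\hgt\fq=\delta(\fq)-1$. If $e\geq1$ we apply
Theorem~\eqref{T:basechange}~(ii).

If $e=0$, then the normalization of $R/\fq$ is a power series ring $k\ps{\pi}$,
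finite over $R$. As $A\otimes_Rk\ps{\pi}=F\ps{\pi}$, the residue fields of $\fq$
and $\fr$ are $k\ls{\pi}$ and $F\ls{\pi}$. Let $Z$ be a projective
$k\ps{\pi}$-scheme with a point over $F\ls{\pi}$. It has a point over
$F\ps{\pi}$, so by the Nullstellensatz it has points over $k\ps{\pi}/(\pi^j)$ for
all $j$. By Greenberg's theorem~\cite{Greenberg} it has a point over $k\ps{\pi}$.
Thus Theorem~\eqref{T:basechange}~(iii) applies.
\end{proof}

\begin{proposition}\label{P:rank}
Let $0<\kappa'<\kappa$. There is a constant $C$ such that
$$\dim\Lambda_{M,\rho}\leq\frac{\rho}{2\kappa'}+C
\qquad\text{for all $M$ and $\rho$.}$$
\end{proposition}
\begin{proof}
We first attach a strong subsystem to an irreducible component $\Lambda$ of
$\Lambda_{M,\rho}$. Let $L$ be its function field, and put
$F=L(u_1,\dots,u_n)$, $A=F\ps{t_1,\dots,t_n}$ and $s=\sum u_it_i$. The generic
point of $\Lambda$ gives an $F$-linear form $\lambda\colon Q_A\to F$ which kills
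$\fm^MQ_A$. Extend each $k$-derivation $\partial$ of $L$ by $\partial u_i=0$, and
let it act on the coefficients of $X_M\otimes F$, $Y_M\otimes F$ and
$Y_M^\vee\otimes F$. Define $A$-submodules
\begin{align*}
P'&=\{x\in P_A:\lambda(b(x,P_A))=0\},\\
Q'&=\{y\in Q_A:(\partial\lambda)(Ay)=0\text{ for all }\partial\}.
\end{align*}
The colength of $P'$ is $p=\rho$. The coordinates of $\lambda$ generate $L$, so
the map $\partial\mapsto\partial\lambda$ is injective. Hence the colength of $Q'$
is $q\geq\dim\Lambda$.

Let $x,x'\in(P':s^a)$. We work modulo $\fm^M$ and differentiate the equation
$\lambda(s^ab(x,x'))=0$. As $\partial s=0$, we obtain
$$(\partial\lambda)(s^ab(x,x'))
=-\lambda(b(\partial x,s^ax'))-\lambda(b(s^ax,\partial x'))=0.$$
The same holds for all $A$-multiples of $x$, so $s^ab(x,x')\in Q'$. Thus
$(P',Q')$ is an $s$-strong subsystem.

If the proposition fails, this construction gives a sequence of $s$-strong
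subsystems over rings $A_\nu=F_\nu\ps{t_1,\dots,t_n}$ with
$2\kappa'q_\nu-p_\nu\to\infty$. The limit ring is
$A_\infty=F_\infty\ps{t_1,\dots,t_n}$, where $F_\infty$ is the ultraproduct of
the fields $F_\nu$. These are separable over $k(u)$, and hence so is $F_\infty$.
It follows that $R(u)\to A_\infty$ is regular. By Lemma~\eqref{L:W}, the ring $R$
has $W(\kappa)$ and $A_\infty/(s)$ has $W(2\kappa)$.

Drop the index $\nu$. By strongness, the images of $(P':s^a)$ and $(Q':s^a)$
modulo $s$ form a subsystem with colengths $(p_a,q_a)$. By
Theorem~\eqref{T:large} there is a constant $C_1$ such that, for almost all
$\nu$, we have $p_a\geq2\kappa'q_a$ whenever $q_a>C_1$. Let $a_0$ be the least
integer with $q_{a_0}\leq C_1$. The subsystem
$\bigl((P':s^{a_0}),(Q':s^{a_0})\bigr)$ is $s$-strong, and its colengths satisfy
$$2\kappa'\tilde q-\tilde p\geq2\kappa'q-p\to\infty.$$
Lemmas~\eqref{L:curves} and~\eqref{L:thin}~(ii), with $c=\kappa$ and
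$\gamma=2\kappa'$, now give $\kappa'\geq\kappa$. This is a contradiction.
\end{proof}

\section{Zeros of systems of quadratic forms}

The rank estimate will show that the zeros modulo $\fm^M$ cannot all lie in a
subspace of large codimension. The link is the following standard consequence of
the evaluation of Gauss sums.

\begin{lemma}\label{L:Gauss}
Let $b\colon X\times X\to Y$ be a system over $k$, and let $Z\subseteq X$ be
defined by $b(x,x)=0$. Let $\Lambda_\rho\subseteq Y^\vee$ be the locus where
$\lambda\circ b$ has rank $\rho$. If $X'\subseteq X$ is a linear subspace of
codimension $l$, then
$$\dim(Z\cap X')\leq\dim X-\dim Y+
\max_{\Lambda_\rho\neq\emptyset}\bigl(\dim\Lambda_\rho-\max(l,\rho/2)\bigr).$$
\end{lemma}
\begin{proof}
Spread the data out over a finitely generated subring of $k$ containing $1/2$,
and specialize at a closed point where none of the dimensions changes. We may
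thus assume that the data are defined over a finite field of odd characteristic.
Over an extension $\mathbb{F}$ with $h$ elements and a non-trivial additive
character $\psi$, we have
$$\#(Z\cap X')(\mathbb{F})=h^{-\dim Y}\sum_{\lambda\in Y^\vee(\mathbb{F})}\;
\sum_{x\in X'(\mathbb{F})}\psi\bigl(\lambda(b(x,x))\bigr).$$
The inner sum has absolute value $h^{\dim X-l-\rho'/2}$, where $\rho'$ is the
rank of $\lambda\circ b$ on $X'$. For $\lambda\in\Lambda_\rho$ we have
$\rho'\geq\max(0,\rho-2l)$, that is, $l+\rho'/2\geq\max(l,\rho/2)$. The lemma
follows from the Lang--Weil estimates as $h\to\infty$.
\end{proof}

\begin{theorem}\label{T:main}
Let $k$ be an algebraically closed field of characteristic not $2$. Any $r$
quadratic forms over $K=k\ls{t_1,\dots,t_n}$ in $N>2^nr$ variables have a common
zero in $K^N\setminus\{0\}$.
\end{theorem}
\begin{proof}
The case $n=0$ is classical, so let $n\geq1$. Write the forms as
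$x\mapsto b(x,x)\in K^r$ and choose $P$, $Q$ and $\kappa$ as in
Theorem~\eqref{T:model}. After rescaling the forms we may assume that
$Q\subseteq R^r$. Fix $\kappa'$ with $1<\kappa'<\kappa$ and let $C$ be given by
Proposition~\eqref{P:rank}. The module $P$ is non-zero and torsion-free, so we
can choose $j$ such that $l=\len(P/\fm^jP)$ satisfies $(1-1/\kappa')l>C$.

Let $M\geq j$. Let $Z\subseteq X_M$ be the zero locus of $b(x,x)\in Y_M$, and put
$X'=\fm^jP/\fm^MP$. For every $\rho$ we have
$$\dim\Lambda_{M,\rho}-\max(l,\rho/2)\leq C-(1-1/\kappa')\max(l,\rho/2)<0.$$
Hence $\dim(Z\cap X')<\dim X_M-\dim Y_M$ by Lemma~\eqref{L:Gauss}. On the other
hand, $Z$ contains the origin and is defined by $\dim Y_M$ equations, so
$\dim Z\geq\dim X_M-\dim Y_M$. Consequently, for every $M\geq j$ there is an
element
$$x_M\in P\setminus\fm^jP\quad\text{with}\quad b(x_M,x_M)\in\fm^MR^r.$$

Choose generators $e_i$ of $P$. The equation $b(\sum\xi_ie_i,\sum\xi_ie_i)=0$ is
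a system of polynomial equations over $R$ in the unknowns $\xi_i$. The strong
approximation theorem~\cite{PP} states that, for $M$ large enough, every solution
modulo $\fm^M$ of such a system is congruent modulo $\fm^j$ to a solution in $R$.
Thus there is an $x\in P$ with $b(x,x)=0$ and $x\equiv x_M$ modulo $\fm^jP$. In
particular $x\neq0$.
\end{proof}

For a field $F$ we let $u_r(F)$ be the supremum of the numbers of variables of
the systems of $r$ quadratic forms over $F$ that have no non-trivial zero.

\begin{corollary}\label{C:henselian}
Let $A$ be an excellent henselian local domain of dimension $n$ which contains a
field. Assume that its residue field $k$ is algebraically closed of
characteristic not $2$. If $F$ is a finitely generated extension of transcendence
degree $m$ of the fraction field of $A$, then
$$u_r(F)=2^{n+m}r\qquad\text{for all }r\geq1.$$
\end{corollary}
\begin{proof}
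Suppose that a field $E$ satisfies $u_r(E)\leq cr$ for all $r$. Then so does
every finite extension of $E$, by restriction of scalars. Moreover
$u_r(E(z))\leq2cr$. Indeed, a polynomial zero of degree less than $D$ is
described by $2rD+O(1)$ quadratic forms over $E$ in $ND$ variables. For the upper
bound it is therefore enough to treat the fraction field of $A$.

The completion $\widehat A$ is finite over a subring $k\ps{t_1,\dots,t_n}$. By
Popescu's theorem~\cite{Popescu}, every solution in $\widehat A$ of a polynomial
system over $A$ is a limit of solutions in $A$. In particular $\widehat A$ is a
domain. Theorem~\eqref{T:main} gives a non-trivial zero over $\widehat A$, and
hence one over $A$.

For the lower bound, a maximal chain of primes of $A$ and a transcendence basis
give a valuation of $F$ with value group $\mathbb{Z}^{n+m}$. Choose elements
$a_i$ whose values form a basis. The Pfister form
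$\bigotimes_i\langle1,a_i\rangle$ is anisotropic, because the values of its
coefficients are distinct modulo $2$. Now take $r$ copies of it in disjoint sets
of variables.
\end{proof}

\begin{remark}
The corollary applies to the field of meromorphic functions on an irreducible
germ of a complex analytic space.
\end{remark}

\appendix
\section{Limits of local rings}\label{A:limits}

Our families are indexed by a set with an ultrafilter, to which the words
\emph{almost all} and \emph{limit} refer. We assume that some integer valued
function on the index set tends to infinity. This can always be arranged by
taking the product of the index set with $\mathbb{N}$.

Let $(A_\nu,\fm_\nu)$ be local $R$-algebras of bounded embedding dimension. Their
\emph{limit} $A_\infty$ is the inverse limit over $j$ of the ultraproducts of the
rings $A_\nu/\fm_\nu^j$. It is called the cataproduct in~\cite{Schoutens}. It is
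a complete noetherian local ring, and $A_\infty/\fm_\infty^j$ is the ultraproduct
of the $A_\nu/\fm_\nu^j$. In particular, a limit of regular local rings of
dimension $d$ is regular of dimension $d$. If elements $s_\nu\in\fm_\nu$ have
limit $s$, then $A_\infty/(s)$ is the limit of the rings $A_\nu/(s_\nu)$.

Let $P$ be a finitely generated $R$-module. Submodules
$P'_\nu\subseteq P_{A_\nu}$ have a limit $P'_\infty\subseteq P_{A_\infty}$, whose
image modulo $\fm_\infty^j$ is the ultraproduct of the images of the $P'_\nu$
modulo $\fm_\nu^j$. Inclusions, and relations of the form
$b(P',P'')\subseteq Q'$, pass to the limit. If almost all the modules $P'_\nu$
have the same finite colength, then so does $P'_\infty$. The same holds for
$P'_\nu+s_\nu^jP_{A_\nu}$ and $P'_\infty+s^jP_{A_\infty}$.

We use Andr\'e's theorem~\cite{Andre} throughout: a flat local homomorphism from
an excellent local ring is regular if its closed fiber is geometrically regular.

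\begin{lemma}\label{L:regular}
\leavevmode
\begin{enumerate}
\item Let $\fp_\nu\supseteq\fp$ be primes of $R$ with
$\delta(\fp)-\delta(\fp_\nu)=e$, such that each element of $R\setminus\fp$ lies
outside almost all $\fp_\nu$. Let $A_\infty$ be the limit of the rings
$R_{\fp_\nu}$. Then $R_\fp\to A_\infty$ is a regular local homomorphism with
closed fiber of dimension $e$.
\item Let $(A_\nu)$ be any family as above and let $A'$ be the limit of the rings
$A_\nu(u)$. Then $A_\infty(u)\to A'$ is a regular local homomorphism, and
$\fm_\infty A'$ is the maximal ideal of $A'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $E$ be the residue field of $\fp$ and let $L/E$ be a finite purely
inseparable extension. Choose a finite $R/\fp$-subalgebra $S\subseteq L$ with
fraction field $L$. The regular locus of $S$ is open, so $S\otimes_RR_{\fp_\nu}$
is regular local of dimension $e$ for almost all $\nu$. The quotients of these
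rings by $\fp_\nu$ have bounded length. Their limit is therefore
$S\otimes_RA_\infty=L\otimes_EA_\infty/\fp A_\infty$. This shows that the closed
fiber is geometrically regular of dimension $e$. Both $R_\fp$ and $A_\infty$ are
regular and their dimensions differ by $e$, so the map is
flat~\cite[Thm.~23.1]{Matsumura}.

(ii) The ideal $\fm_\infty A'$ is maximal by construction, and the two rings have
the same Hilbert function. Hence the map is flat by the local criterion. Let
$F_\nu$ be the residue field of $A_\nu$ and let $F$ be the ultraproduct of these
fields. It remains to see that the ultraproduct of the fields $F_\nu(u)$ is
separable over $F(u)$. In characteristic $\ell>0$, a finite $\ell$-independent
subset of $F$ is $\ell$-independent in almost all $F_\nu$. Together with $u$ it
is $\ell$-independent in almost all $F_\nu(u)$, and thus in their ultraproduct.
So an $\ell$-basis of $F(u)$ remains $\ell$-independent, which proves
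separability.
\end{proof}

\end{document}
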